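# The eternal solutions of the homogeneous Boltzmann equation for Maxwell molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all probability-valued solutions of the spatially homogeneous Boltzmann equation for Maxwell molecules that exist for all $t\in\mathbb R$. The result holds in every dimension $d\ge2$, with or without angular cutoff, and assumes only that the collision integral converges. The solutions are in bijection with pairs consisting of a velocity and a measure on the interval $(0,2]$ of stability indices. In particular, every eternal solution with finite energy is a stationary Maxwellian. This settles Villani's conjecture on eternal solutions for Maxwell molecules.

## 1. Introduction

### 1.1 The equation

Let $d\ge 2$. We consider
$$\partial_tf(v)=\int_{\mathbb R^d}\int_{S^{d-1}}b\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big)\big[f(v')f(v_*')-f(v)f(v_*)\big]\,d\sigma\,dv_*,$$
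where $v',v'_*=\frac12(v+v_*\pm|v-v_*|\sigma)$. By the symmetry $\sigma\to-\sigma$, we may take the Borel function $b\ge0$ to be supported in $[0,1]$.

Fix a unit vector $e$, and let $\kappa$ be the image of $b(e\cdot\sigma)d\sigma$ under $s=(1-e\cdot\sigma)/2$. It is an absolutely continuous measure on $(0,\frac12]$. We assume only that the momentum transfer is finite and nonzero:
$$0<\bar\kappa:=\int s\,\kappa(ds)<\infty .$$
The kernel is *cutoff* if the total mass $|\kappa|$ is finite. True Maxwell molecules have $\kappa(ds)\asymp s^{-5/4}ds$.

Let $\varphi_t(\xi)=\int e^{i\xi\cdot v}f_t(dv)$. Bobylev's form of the equation [Bo] is
$$\partial_t\varphi=Q[\varphi]:=\int q_s[\varphi]\,\kappa(ds),\qquad q_s[\varphi](\xi)=\mathbb E_\omega\big[\varphi(\xi^+)\varphi(\xi^-)\big]-\varphi(\xi).\tag{1}$$
Here $\omega$ is uniform on the unit sphere of $\xi^\perp$, and
$$\xi^+=(1-s)\xi+\sqrt{s(1-s)}\,|\xi|\omega,\qquad \xi^-=\xi-\xi^+ .$$
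Thus $\xi^+\perp\xi^-$, $|\xi^+|^2=(1-s)|\xi|^2$ and $|\xi^-|^2=s|\xi|^2$.

For a finite measure $\nu$ on $\mathbb R^d$ and a function $F\ge0$ on $(0,\infty)$, put
$$G_\nu(r)=\int\min(1,r^2|v|^2)\,\nu(dv),\qquad KF(r)=\int F(r\sqrt s)\,\kappa(ds).$$

**Definition.** A *solution* on a time interval is a weakly continuous family of probability measures $f_t$ such that $t\mapsto KG_{f_t}(1)$ is locally integrable and (1) holds in time-integrated form for every $\xi$. It is *eternal* if the interval is $\mathbb R$.

The integrability condition says exactly that $q_s[\varphi_t](\xi)$ is $\kappa$-integrable, locally in $(t,\xi)$; see Lemma 5 and (13). It is void for cutoff kernels, and it holds whenever the energy is locally bounded. Dirac masses count as Maxwellians of temperature zero.

### 1.2 Previous results

Villani [Vi, Ch. 1, §2.9] raised the problem of eternal solutions. The conjecture is that the only ones with finite energy are the Maxwellians.

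For Maxwell molecules, Bobylev and Cercignani [BC] proved this for solutions having **finite moments of all orders**. They also constructed self-similar eternal solutions of infinite energy, so some moment condition is necessary. The stability of these solutions is studied in [CK, MYZ]. Stationary and self-similar solutions of related kinetic models are described probabilistically in [BL, BLM, MV].

Lu and Mouhot [LM] proved the conjecture for cutoff hard potentials. They use a rate of convergence to equilibrium that depends only on the conserved quantities. For Maxwell molecules no such rate exists [CL].

To my knowledge, both the finite-energy conjecture for Maxwell molecules and the classification problem have remained open.

### 1.3 New results

Define
$$\lambda(\alpha)=\int\big(s^{\alpha/2}+(1-s)^{\alpha/2}-1\big)\,\kappa(ds)\in(-\infty,\infty].$$
This function is strictly decreasing where finite, and $\lambda(2)=0$. Let $\mathcal M$ be the set of finite measures $\mu\ge0$ on $(0,2]$ with $\int e^{t\lambda}d\mu<\infty$ for all $t>0$. For cutoff kernels, every finite measure belongs to $\mathcal M$. Put
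$$H^\mu_t(r)=\int r^\alpha e^{t\lambda(\alpha)}\,\mu(d\alpha).$$

**Theorem 1.**

**(a)** For each $\mu\in\mathcal M$ there is exactly one eternal solution $\varphi^\mu$ with
$$e^{-H_t^\mu(|\xi|)}\le\varphi^\mu_t(\xi)\le\frac1{1+H_t^\mu(|\xi|)}\qquad\text{for all }t,\xi.\tag{2}$$

**(b)** The map $(u,\mu)\mapsto e^{iu\cdot\xi}\varphi^\mu_t(\xi)$ is a bijection from $\mathbb R^d\times\mathcal M$ onto the set of all eternal solutions.

**(c)** For cutoff kernels,
$$\varphi_t^\mu(\xi)=\mathbb E\exp\Big(-\int|\xi|^\alpha e^{t\lambda(\alpha)}W(\alpha)\,\mu(d\alpha)\Big),\tag{3}$$
where $W(\alpha)$ is the martingale limit defined in Section 5. In general, $\varphi^\mu$ is the limit of (3) as the cutoff is removed.

The measures $\mu=a\delta_\alpha$ give the Maxwellians when $\alpha=2$ and the Bobylev–Cercignani solutions when $\alpha<2$.

**Corollary 2.** An eternal solution that has finite energy at one time is a stationary Maxwellian. It suffices that, at one time, all moments of order less than $2$ are finite.

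**Corollary 3.** Every eternal solution is, at each time, a mixture of Maxwellians centred at one fixed velocity. It converges weakly to a Maxwellian as $t\to-\infty$. Unless it is a stationary Maxwellian, it converges vaguely to zero as $t\to+\infty$.

**Corollary 4.** Fix $E<\infty$ and a metric for weak convergence. The distance from $f_t$ to the set of all Maxwellians tends to zero as $t\to\infty$, uniformly over all solutions on $[0,\infty)$ with energy at most $E$.

By contrast, convergence to the Maxwellian of the same energy can be arbitrarily slow [CL]. We do not treat soft potentials or the inhomogeneous equation.

### 1.4 Method

The main idea comes from the solution of smoothing equations by Meiners and Mentemeier [MM], which builds on [Ca]. Iterating their equation along a branching tree produces an infinitesimal triangular array. Its Lévy exponent satisfies a linear equation, which is solved by a Choquet–Deny theorem. They consider fixed points, and note that the Boltzmann equation is not directly of their form.

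We apply this idea in space-time, running the tree back to $t=-\infty$. Three new difficulties arise. The law at the leaves changes with the depth, the maps $\xi\mapsto\xi^\pm$ are nonlinear, and the branching rate may be infinite. Lemmas 7 and 8 handle the first two with constants independent of the cutoff, and Lemma 9 handles the third.

The result is analogous to the description of entire Fisher–KPP solutions by measures [HN, GWZ]. Solutions are also recovered from a linearised equation in [GWZ].

## 2. Preliminaries

We identify radial functions of $\xi$ with functions of $r=|\xi|$. We write $\langle F\rangle(r)$ for the average of $F$ over the sphere of radius $r$. For radial $F$, put $F_+=F(r\sqrt{1-s})$ and $F_-=F(r\sqrt s)$.

Let $\mathcal C$ be the set of functions $F:(0,\infty)\to[0,\infty)$ such that $F$ is nondecreasing and $F/r^2$ is nonincreasing. It contains every $G_\nu$, every $H^\mu_t$, and $r^\alpha$ for $0\le\alpha\le2$. The operator $K$ preserves both monotonicity properties. For $F\in\mathcal C$,
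$$(1-s)F\le F_+\le F,\qquad sF\le F_-\le F.\tag{4}$$

Put $\psi_\nu(\xi)=\int(1-e^{i\xi\cdot v})\nu(dv)$. There is $c=c(d)>0$ such that
$$0\le\operatorname{Re}\psi_\nu\le2G_\nu,\qquad\langle\psi_\nu\rangle\ge cG_\nu,\qquad\int|1-e^{i\xi\cdot v}|^2\nu(dv)\le4G_\nu(|\xi|).\tag{5}$$
For the middle bound, note that the average of $1-\cos(\rho\sigma_1)$ over $\sigma\in S^{d-1}$ is positive for $\rho>0$. It is asymptotic to $\rho^2/(2d)$ at $0$ and tends to $1$ at infinity. We also use $\nu(|v|\ge1/r)\le G_\nu(r)$.

**Lemma 5.** If $\varphi$ is the characteristic function of $f$, then $|q_s[\varphi](\xi)|\le4G_f(|\xi|\sqrt s)$.

*Proof.* Put $z=(v-w)/2$. Symmetrising in $v,w$ gives
$$q_s[\varphi](\xi)=\iint e^{i\xi\cdot(v+w)/2}\,\mathbb E_\omega\big[\cos(\xi\cdot z-2\xi^-\!\cdot z)-\cos(\xi\cdot z)\big]f(dv)f(dw).$$
Since $\mathbb E_\omega\xi^-=s\xi$, Taylor's formula bounds the modulus of the inner expectation by
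$$2s|\xi\cdot z|\,|\sin(\xi\cdot z)|+2s|\xi|^2|z|^2\le s|\xi|^2|v-w|^2 .$$
That modulus is also at most $2$. Now use $|v-w|^2\le2|v|^2+2|w|^2$. ∎

### Cutoff kernels

Suppose $|\kappa|<\infty$. Consider the branching process in which each particle $\xi$ splits into $\xi^+,\xi^-$ at rate $\kappa(ds)$, with $\omega$ uniform. Let $\xi_j(t)$ be the particles at time $t$, starting from $\xi$. The Cauchy problem has a unique solution for every initial probability measure, given by the Wild–McKean formula [Wi, Mc]:
$$\varphi_t(\xi)=\mathbb E\prod_j\varphi_0(\xi_j(t)).\tag{6}$$
The associated linear semigroup is $P_tF(\xi)=\mathbb E\sum_jF(\xi_j(t))=e^{tL}F(\xi)$, where
$$LF(\xi)=\int\mathbb E_\omega\big[F(\xi^+)+F(\xi^-)-F(\xi)\big]\kappa(ds).$$
It commutes with dilations and orthogonal maps.

The operator $L+|\kappa|$ is positive, and is bounded on the bounded functions on any ball centred at $0$. This gives a **comparison principle** for locally bounded functions that are absolutely continuous in $t$:
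$$\partial_ty\le Ly+R\quad\Longrightarrow\quad y_t\le P_ty_0+\int_0^tP_{t-\tau}R_\tau\,d\tau .$$
To prove it, multiply by $e^{|\kappa|t}$, integrate and iterate.

Suppose $\varphi$ is a solution, $|\tilde\varphi|\le1$ and $|\partial_t\tilde\varphi-Q[\tilde\varphi]|\le R$. Taking $y=|\varphi-\tilde\varphi|$ gives
$$|\varphi_t-\tilde\varphi_t|\le P_t|\varphi_0-\tilde\varphi_0|+\int_0^tP_{t-\tau}R_\tau\,d\tau.\tag{7}$$
Taking the positive part of the difference shows that $[0,1]$-valued subsolutions and supersolutions of (1) stay ordered.

### General kernels

Let $\kappa_m$ be the restriction of $\kappa$ to $[1/m,1/2]$. Always take $m\ge m_0$, where $\kappa_{m_0}\ne0$. Write $P_t^m,L_m,K_m,\lambda_m$ for the corresponding objects.

We use the tagged fragment of fragmentation theory [Be]. Let $S_t$ be the driftless subordinator that jumps by $-\frac12\log s$ at rate $s\kappa(ds)$ and by $-\frac12\log(1-s)$ at rate $(1-s)\kappa(ds)$. It is finite because $\bar\kappa<\infty$. Keeping only the jumps with $s\ge1/m$ gives $S^m_t\uparrow S_t$. For radial $F\ge0$, comparison of generators shows that
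$$P_t^mF(r)=\mathbb E\big[e^{2S_t^m}F(re^{-S_t^m})\big].\tag{8}$$
Define $P_tF$ by the same formula with $S_t$. Then $P_tr^\alpha=e^{t\lambda(\alpha)}r^\alpha$ for $t>0$, and
$$F\le P^m_tF\uparrow P_tF\le e^{tK}F:=\sum_{n\ge0}\frac{t^n}{n!}K^nF\qquad(F\in\mathcal C).\tag{9}$$

The first inequality and the monotone convergence hold because $y\mapsto e^{2y}F(re^{-y})$ is continuous and nondecreasing. For the last inequality, write $L_m=K_m+J_m$ on radial functions, where $J_mF=\int(F_+-F)\,d\kappa_m$. These two operators commute, and $e^{tJ_m}F\le F$ since $F$ is nondecreasing.

Both $P_t^m$ and $P_t$ preserve the monotonicity properties defining $\mathcal C$.

## 3. Estimates independent of the cutoff

In this section $|\kappa|<\infty$.

**Lemma 6.** Let $F\in\mathcal C$ and $U_t=P_tF$. Then
$$\int_0^tP_{t-\tau}(U_\tau\,KU_\tau)\,d\tau\le2\big(U_t^2-P_t(F^2)\big),\tag{10}$$
$$\mathbb E\Big(\sum_jF(|\xi_j(t)|)\Big)^2\le4U_t^2.\tag{11}$$

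*Proof.* Since $\partial_tU=LU$,
$$(\partial_t-L)(U^2)=\int\big[2UU_--U_-^2-(U-U_+)^2\big]\kappa(ds).$$
By (4), $U_-^2\le UU_-$ and $(U-U_+)^2\le s^2U^2\le\frac12UU_-$. Hence $(\partial_t-L)(U^2)\ge\frac12U\,KU$. Duhamel's formula gives (10).

Let $w_t$ be the left side of (11). Conditioning on the first split gives
$$\partial_tw=Lw+2\int U_+U_-\,d\kappa\le Lw+2U\,KU,\qquad w_0=F^2.$$
Comparison and (10) give (11). ∎

The next lemma bounds the linear evolution by the nonlinear one. Write $\bar G_f$ for $G_\nu$ when $\nu$ is the law of $V-V'$, with $V,V'$ independent of law $f$.

**Lemma 7.** There is $C=C(d)$ such that every solution on $[0,\infty)$ satisfies
$$\min(1,P_t\bar G_{f_0})\le C\,\langle1-|\varphi_t|\rangle.$$

*Proof.* Start the branching process from a uniform point on the sphere of radius $r$. Put $U=P_t\bar G_{f_0}(r)$, which we may assume positive, and
$$Y=\sum_j\big(1-|\varphi_0(\xi_j(t))|^2\big).$$
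By (5) and (11), $\mathbb EY\ge cU$ and $\mathbb EY^2\le16U^2$. The Paley–Zygmund inequality gives $\mathbb P(Y\ge cU/2)\ge c^2/64$. By (6) and the inequality $|z|\le e^{-(1-|z|^2)/2}$,
$$\langle1-|\varphi_t|\rangle(r)\ge\mathbb E\big[1-e^{-Y/2}\big]\ge\frac{c^2}{64}\big(1-e^{-cU/4}\big).\qquad∎$$

For a spherical harmonic $Y$ of degree $\ell\ge1$ with $|Y|\le1$, let $F^Y(r)$ be the average of $F(r\sigma)Y(\sigma)$ over $S^{d-1}$. Let $p_\ell$ be the associated Gegenbauer polynomial (Chebyshev if $d=2$), normalised by $p_\ell(1)=1$. On $[-1,1]$ we have $|p_\ell|\le1$, with equality at finitely many points. Since $\kappa$ is absolutely continuous,
$$\gamma_\ell:=\int s\big(1-|p_\ell(\sqrt s)|\big)\kappa(ds)>0.$$

**Lemma 8.** Let $\nu$ be a finite measure, $\psi_t=P_t\psi_\nu$ and $U_t=P_tG_\nu$.

1. There is a finite measure $\nu_t$ with $\psi_t=\psi_{\nu_t}$ and $U_t=G_{\nu_t}$.
2. Every solution on $[0,\infty)$ satisfies
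$$|\varphi_t-e^{-\psi_t}|\le P_t|\varphi_0-e^{-\psi_0}|+16U_t^2.$$
3. If $\ell\ge2$, then $|\psi_t^Y|\le2e^{-\gamma_\ell t}U_t$. If $\ell=1$ and $0<a<1$, then
$$|\psi_t^Y(ar)-a\psi_t^Y(r)|\le4e^{-\gamma_1t}U_t(r).$$

*Proof.* **1.** For fixed $s$, the variables $\xi^\pm\cdot v$ and $\xi\cdot v^\pm$ have the same law. To see this, use an orthogonal map exchanging the directions of $\xi$ and $v$. So $L$ has the same effect on $1-e^{i\xi\cdot v}$ whether it acts in $\xi$ or in $v$. The two actions commute, so the same holds for $P_t$.

Take $\nu_t(A)=\int P_t1_A\,d\nu$. Then $\psi_{\nu_t}=\psi_t$. Also $G_{\nu_t}=U_t$, because $\min(1,r^2|v|^2)$ depends only on the product $r|v|$.

**2.** By part 1,
$$\Delta:=\psi_t(\xi^+)+\psi_t(\xi^-)-\psi_t(\xi)=\int(1-e^{i\xi^+\cdot v})(1-e^{i\xi^-\cdot v})\,\nu_t(dv).$$
Cauchy–Schwarz and (5) give $|\Delta|^2\le16UU_-$. The segment from $\psi_t(\xi)$ to $\psi_t(\xi)+\Delta$ lies in the half-plane $\operatorname{Re}z\ge0$. Taylor's formula therefore gives
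$$\big|Q[e^{-\psi}]-\partial_te^{-\psi}\big|\le\int\mathbb E_\omega\big|e^{-\psi-\Delta}-e^{-\psi}+\Delta e^{-\psi}\big|\,\kappa(ds)\le8U\,KU.$$
Apply (7) and (10).

**3.** The direction of $\xi^+$ is uniform among the unit vectors having scalar product $\sqrt{1-s}$ with $\xi/|\xi|$. The same holds for $\xi^-$ with $\sqrt s$. The Funk–Hecke formula gives
$$(LF)^Y=\int\big[p_\ell(\sqrt{1-s})\,(F^Y)_++p_\ell(\sqrt s)\,(F^Y)_--F^Y\big]\kappa(ds).$$
Thus $y=|(P_tF)^Y|$ satisfies $\partial_ty\le L'y$, where
$$L'y=\int\big[y_++|p_\ell(\sqrt s)|\,y_--y\big]\kappa(ds).$$
By (4), $L'U\le LU-\gamma_\ell U$, so $e^{-\gamma_\ell t}U_t$ is a supersolution. The comparison principle holds for $L'$ with the same proof. Hence
$$|F^Y|\le CG_\nu\quad\Longrightarrow\quad|(P_tF)^Y|\le Ce^{-\gamma_\ell t}U_t.\tag{12}$$

For $|\xi|\le r$, Taylor's formula gives
$$\Big|\psi_\nu(\xi)+i\xi\cdot\int_{|v|\le1/r}v\,\nu(dv)\Big|\le2G_\nu(r).$$
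Harmonics of degree at least $2$ are orthogonal to linear functions, so for them $|\psi_\nu^Y|\le2G_\nu$. The same bound gives $|\psi_\nu(a\xi)-a\psi_\nu(\xi)|\le4G_\nu(|\xi|)$. Apply (12) to these two functions. ∎

## 4. Removing the cutoff

From now on $\kappa$ is general. For a given solution write $G_t=G_{f_t}$. Eternal solutions have more integrability than the definition requires.

**Lemma 9.** For an eternal solution, a compact interval $I$ and any $T,r>0$,
$$\sup_{t\in I}e^{TK}G_t(r)<\infty.$$

*Proof.* Put $g_t=1-\operatorname{Re}\varphi_t$. By tightness, choose $r_0>0$ such that $g_t(\xi)\le\frac12$ for $|\xi|\le r_0$ and $t\in I+[0,2T]$. We work in this range of $t$, with $r\le r_0$.

Let $h_t(r)$ be the average of $g_t$ over the ball $B_r$. By (5) and $G_t\in\mathcal C$, we have $h_t\ge cG_t/2$. The shell $B_r\setminus B_{r\sqrt{1-s}}$ has relative volume at most $sd/2$. Hence
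$$h-h_+\le s\,d\,G\le\frac{2d}{c}\,sh.$$

Let $\xi$ be uniform in $B_r$. The directions of $\xi^+,\xi^-$ form a uniform orthonormal pair, independent of $|\xi|$. Their joint law is invariant under changing either sign. Therefore
$$\mathbb E\big[(1-\varphi(\xi^+))(1-\varphi(\xi^-))\big]=\mathbb E\big[g(\xi^+)g(\xi^-)\big]\le\tfrac12h_-.$$
It follows that
$$-\mathbb E\,q_s[\varphi](\xi)=h_++h_--h-\mathbb E\big[g(\xi^+)g(\xi^-)\big]\ge\tfrac12h_--\frac{2d}{c}\,sh.\tag{13}$$

Average (1) over $B_r$, which Lemma 5 permits. We obtain $\partial_th\ge\frac12Kh-Ch$ with $C=2d\bar\kappa/c$. For $t_0\in I$, the function $y_t=e^{C(t-t_0)}h_t\ge0$ thus satisfies
$$y_t\ge h_{t_0}+\tfrac12\int_{t_0}^tKy_\tau\,d\tau .$$
Since $K$ involves only smaller radii, we may iterate. This gives
$$e^{TK}h_{t_0}(r_0)\le y_{t_0+2T}(r_0)\le2e^{2CT}.$$
The claim follows at $r_0$, and then at all $r$ by the two monotonicity properties. ∎

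**Lemma 10.** Let $\varphi$ be eternal. Let $\varphi^m$ be the solution with kernel $\kappa_m$ that equals $\varphi_{t_0}$ at time $t_0$. Then $\varphi^m\to\varphi$ locally uniformly on $[t_0,\infty)\times\mathbb R^d$.

*Proof.* By Lemma 5, $\varphi$ solves the cutoff equation up to an error of at most $4(K-K_m)G_t$. For $|\xi|\le r$ and $t_0\le t\le t_0+T$, (7) and (9) give
$$|\varphi_t(\xi)-\varphi^m_t(\xi)|\le4\int_{t_0}^{t_0+T}e^{TK}(K-K_m)G_\tau(r)\,d\tau.$$
Since $e^{TK}KG_\tau\le e^{(T+1)K}G_\tau$, the right side tends to zero by Lemma 9 and dominated convergence. ∎

**Lemma 11.** Let $\mu\in\mathcal M$ and $H=H^\mu$. For $\tau\le t$ put $D_{\tau,t}=P_{t-\tau}(H_\tau^2)$. Then $D_{\tau,t}\to0$ pointwise as $\tau\to-\infty$. If two eternal solutions satisfy $|\varphi_\tau-\tilde\varphi_\tau|\le CH_\tau^2$, then $|\varphi_t-\tilde\varphi_t|\le CD_{\tau,t}$.

*Proof.* We have
$$D_{\tau,t}(r)=\iint r^{\alpha+\beta}e^{t(\lambda(\alpha)+\lambda(\beta))}\,e^{-(t-\tau)[\lambda(\alpha)+\lambda(\beta)-\lambda(\alpha+\beta)]}\,\mu(d\alpha)\mu(d\beta).$$
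The bracket is positive, since $\lambda(\alpha+\beta)<\lambda(\alpha)$ and $\lambda(\beta)\ge0$. Dominated convergence gives the first claim.

Also $\lambda_m(\alpha+\beta)\le\lambda(\alpha)$, so the same domination gives $P^m_{t-\tau}(H^2_\tau)\to D_{\tau,t}$. Apply (7) to the cutoff solutions started at time $\tau$, and use Lemma 10. ∎

**Lemma 12.** Let $f^n$ be solutions on intervals exhausting $\mathbb R$, either all with kernel $\kappa$ or with kernels $\kappa_n$. Suppose that for each $T$ there is $F_T\in\mathcal C$ with
$$F_T(0+)=0,\qquad KF_T<\infty,\qquad G_{f_t^n}\le F_T\quad(|t|\le T).$$
Then a subsequence of the characteristic functions converges locally uniformly to an eternal solution with kernel $\kappa$.

*Proof.* The bound gives tightness, hence equicontinuity in $\xi$. Lemma 5 gives $|q_s[\varphi^n_t](\xi)|\le4F_T(|\xi|\sqrt s)$, hence equicontinuity in $t$. Apply Arzelà–Ascoli, and pass to the limit in (1) by dominated convergence. The limit also satisfies $G_t\le F_T$ for $|t|\le T$. ∎

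## 5. Construction: proof of Theorem 1(a) and (c)

Fix $\mu\in\mathcal M$ and write $H=H^\mu$.

**Cutoff kernels.** Here $\partial_tH=LH$. Put $\Delta=H_++H_--H$, which is nonnegative by (4). The inequality $e^{-\Delta}-1\ge-\Delta$ shows that $e^{-H}$ is a subsolution of (1).

The function $1/(1+H)$ is a supersolution. With $z=1+H$, $x=1+H_+$ and $y=1+H_-$, it suffices to check that
$$\frac{z^2}{xy}\le2z+1-x-y.$$
The point $(x,y)$ lies in the triangle with vertices $(z,z)$, $(z,1)$ and $(1,z)$. Equality holds at the vertices, and the left side is convex in $(x,y)$. This proves the inequality.

Start the branching process from a unit vector, and consider Biggins' martingales [Bi]
$$W_\tau(\alpha)=e^{-\tau\lambda(\alpha)}\sum_j|\xi_j(\tau)|^\alpha,\qquad0<\alpha\le2.$$
By (11), $\mathbb EW_\tau(\alpha)^2\le4$. So $W_\tau(\alpha)$ converges in $L^2$ to $W(\alpha):=\limsup_{n\to\infty}W_n(\alpha)$, which is jointly measurable. Dominated convergence gives $\mathbb E\int|W_\tau-W|\,d\mu\to0$.

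The function $e^{-H_t(r)}$ is completely monotone in $r^2$ and tends to $1$ at $0$. It is therefore the characteristic function of a mixture of centred Maxwellians. By (6), the solution started from $e^{-H_{t-\tau}}$ at time $t-\tau$ has, at time $t$, the value
$$\mathbb E\exp\Big(-\int r^\alpha e^{t\lambda(\alpha)}W_\tau(\alpha)\,\mu(d\alpha)\Big).$$
It satisfies (2) by comparison, and converges to (3) as $\tau\to\infty$. The limit is continuous at $\xi=0$ by (2), so it is a characteristic function. It solves (1) by bounded convergence. It is also completely monotone in $r^2$.

**General kernels.** Let $\varphi^m$ be the eternal solution just constructed from $\kappa_m$ and $\mu$. On $(0,2]$ we have $0\le\lambda_m\uparrow\lambda$. By (2) and (5), $G_{f_t^m}\le H_T/c$ for $|t|\le T$. Moreover $KH_T<\infty$, because
$$\int s^{\alpha/2}\kappa(ds)\le\lambda(\alpha)+\bar\kappa.$$
By Lemma 12, every subsequence of $\varphi^m$ has a further subsequence converging to an eternal solution. Any such limit satisfies (2) and is completely monotone in $r^2$.

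**Uniqueness.** The bounds (2) imply
$$|\varphi^\mu_t-e^{-H_t}|\le H_t^2.\tag{14}$$
By Lemma 11, at most one eternal solution satisfies (2). In particular, the whole sequence $\varphi^m$ converges. ∎

## 6. Classification: proof of Theorem 1(b)

### Injectivity

Suppose $(u,\mu)$ and $(u',\mu')$ give the same solution. Since $\varphi^\mu$ and $\varphi^{\mu'}$ are positive, $u=u'$. By (2), $H^\mu\ge\log(1+H^{\mu'})$, and symmetrically. Hence
$$|H^\mu_\tau-H_\tau^{\mu'}|\le\big(H_\tau^{\mu+\mu'}\big)^2.$$
Apply $P_{-\tau}$ and let $\tau\to-\infty$. Lemma 11 gives $H_0^\mu=H_0^{\mu'}$. Uniqueness of Laplace transforms gives $\mu=\mu'$.

### Surjectivity

Let $f$ be any eternal solution. Put $A_t(r)=G_t(r)+r^2$. Then $A_t\in\mathcal C$ and $A_t(0+)=0$. By (9) and Lemma 9, $P_1A_t<\infty$. Constants $C_t$ below may depend on $t$, $f$ and $\kappa$, but not on $n$ or $r$.

**Step 1: a bound uniform in the past.** Let $n\ge-t$. Apply Lemma 7 to the cutoff solutions started from $f_{-n}$ at time $-n$, and let $m\to\infty$. Lemma 10, (9) and (5) give
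$$\min\big(1,P_{t+n}\bar G_{f_{-n}}\big)\le C\langle1-|\varphi_t|\rangle\le2CG_t .$$
Choose $r_t>0$ with $2CG_t(r_t)<1$. For $r\le r_t$ the minimum can be dropped. For $r>r_t$, use that $r^{-2}P_{t+n}\bar G_{f_{-n}}(r)$ is nonincreasing. We obtain
$$P_{t+n}\bar G_{f_{-n}}\le C_tA_t.\tag{15}$$
In particular, $\bar G_{f_{-n}}\le C_0A_0$ for all $n\ge0$.

**Step 2: centring.** Let $V_n,V_n'$ be independent with law $f_{-n}$. By Step 1, there is $R$ with $\mathbb P(|V_n-V_n'|\le R)\ge\frac12$ for all $n$. Hence some deterministic translate $X_n$ of $V_n$ satisfies $\mathbb P(|X_n|\le R)\ge\frac12$.

Let $\Gamma_n=G_{\mathrm{law}(X_n)}$. For an independent copy $X_n'$, we have $|X_n|^2\le2|X_n-X_n'|^2+2R^2$ on $\{|X_n'|\le R\}$. Thus $\Gamma_n\le4\bar G_{f_{-n}}+4R^2r^2$, and (15) gives
$$P_{t+n}\Gamma_n\le C_tA_t,\qquad\varepsilon_n:=\Gamma_n(1/n)\to0.\tag{16}$$

For $n\ge R$, let $E_n=\{|X_n|\le n\}$ and $z_n=\mathbb E[X_n\mid E_n]$. Let $\nu_n$ be the law of $X_n-z_n$, and let $\chi_n=1-\psi_{\nu_n}$ be its characteristic function. Then $\varphi_{-n}=e^{ia_n\cdot\xi}\chi_n$ for some $a_n\in\mathbb R^d$.

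Suppose $r=|\xi|\le1/n$. Then
$$r^2|z_n|^2\le2r^2\,\mathbb E[|X_n|^2;E_n]\le2\Gamma_n(r),$$
so $G_{\nu_n}(r)\le6\Gamma_n(r)$. Split $1-\chi_n=\mathbb E[1-e^{i\xi\cdot(X_n-z_n)}]$ according to $E_n$.

- On $E_n$ the linear term has mean zero. The contribution has modulus at most $\frac12r^2\,\mathbb E[|X_n-z_n|^2;E_n]\le\frac12\Gamma_n(r)$.
- We have $\mathbb P(E_n^c)\le\varepsilon_n$. By Cauchy–Schwarz and (5), the remaining contribution has modulus at most $(24\varepsilon_n\Gamma_n(r))^{1/2}$.

Since $\Gamma_n(r)\le\varepsilon_n$, we get $|1-\chi_n|^2\le49\varepsilon_n\Gamma_n$.

Now use $|z-e^{-(1-z)}|\le\frac12|1-z|^2$ for $|z|\le1$, and trivial bounds when $r>1/n$. For all $\xi$,
$$G_{\nu_n}\le6\Gamma_n+(nr)^4,\qquad|\chi_n-e^{-\psi_{\nu_n}}|\le25\varepsilon_n\Gamma_n+2(nr)^4.\tag{17}$$

**Step 3: a limiting Lévy exponent.** By Lemma 10, choose $m_n\ge\max(n,m_0)$ so that the $\kappa_{m_n}$-solution started from $f_{-n}$ is within $1/n$ of $\varphi$ on $[-n,n]\times B_n$. For integers $k\ge-n$, define
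$$\psi_k^n=-ia_n\cdot\xi+P^{m_n}_{k+n}\psi_{\nu_n},\qquad U_k^n=P^{m_n}_{k+n}G_{\nu_n}.$$
We have $\lambda_{m_n}(4)\le\lambda_{m_0}(4)<0$. So, for fixed $k$,
$$P^{m_n}_{k+n}(nr)^4=o(1)\,r^4\qquad(n\to\infty).$$

Equation (1) is invariant under multiplication by $e^{ia\cdot\xi}$. Lemma 8(2), together with (16) and (17), therefore gives
$$U^n_k\le C_k(A_k+r^4),\qquad|\varphi_k-e^{-\psi^n_k}|\le16(U_k^n)^2+o(1).\tag{18}$$
Here $k$ is fixed, and the $o(1)$ is locally uniform in $\xi$.

By Lemma 8(1), there are vectors $\beta_n$ and finite measures $\nu_k^n$ with $G_{\nu_k^n}=U_k^n$ such that
$$\psi_k^n=-i\beta_n\cdot\xi+I_n(\xi),\qquad I_n(\xi)=\int\big(1-e^{i\xi\cdot v}+i\xi\cdot v\,1_{|v|\le1}\big)\nu_k^n(dv).$$
The functions $I_n$ vanish at $0$ and are locally equicontinuous. Indeed, the part of the integral over $|v|\le1$ has gradient at most $|\xi|U_k^n(1)$. The restrictions of $\nu_k^n$ to $|v|>1$ are bounded and tight by (18).

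By (18) again, there is $\delta>0$ such that, for all large $n$ and $|\xi|\le\delta$,
$$|e^{i\beta_n\cdot\xi}-1|=|e^{I_n(\xi)}e^{-\psi_k^n(\xi)}-1|\le1 .$$
This forces $|\beta_n|\le\pi/\delta$.

By Arzelà–Ascoli and a diagonal argument, we may pass to a subsequence along which $\psi_k^n\to\psi_k$ locally uniformly for every $k\in\mathbb Z$. Put $H_k^n=\langle\psi_k^n\rangle$ and $H_k=\langle\psi_k\rangle\ge0$. By (5), $cU_k^n\le H^n_k\le2U_k^n$. Hence (18) gives
$$|\varphi_k-e^{-\psi_k}|\le16c^{-2}H_k^2.\tag{19}$$

**Step 4: isotropy.** Apply Lemma 8(3) with kernel $\kappa_{m_n}$ and time $k+n\to\infty$. Its rates $\gamma_\ell$ are at least those of $\kappa_{m_0}$. The linear term $-ia_n\cdot\xi$ does not affect the quantities estimated there.

In the limit, $\psi_k^Y=0$ for all harmonics of degree at least $2$. For degree $1$, the function $\psi_k^Y(r)$ is linear in $r$. By completeness of the spherical harmonics,
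$$\psi_k(\xi)=H_k(|\xi|)-iu_k\cdot\xi.\tag{20}$$
The vector $u_k$ is real, because $\psi_k(-\xi)=\overline{\psi_k(\xi)}$.

**Step 5: the Choquet–Deny equation.** By (8),
$$H_k^n(r)=\mathbb E\big[e^{2S_1^{m_n}}H_{k-1}^n(re^{-S_1^{m_n}})\big].$$
By (18), the integrand is at most a constant times $e^{2S_1}A_{k-1}(re^{-S_1})+r^4$. This is integrable, since $P_1A_{k-1}<\infty$. Dominated convergence gives $H_k=P_1H_{k-1}$.

Thus the continuous function $h(k,x)=e^{-2x}H_k(e^x)\ge0$ on the group $\mathbb Z\times\mathbb R$ satisfies $h=h*\pi$, where $\pi$ is the law of $(1,S_1)$. We use the following result.

> **Deny's theorem** [De]. Let $\pi$ be a probability measure on a second countable, locally compact abelian group, whose support generates a dense subgroup. Every continuous $h\ge0$ with $h=h*\pi$ equals, almost everywhere, an integral against a positive measure of continuous homomorphisms $\eta$ into $(0,\infty)$ satisfying $\int\eta(-y)\pi(dy)=1$.

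The support of $S_1$ contains $0$ and the support of its Lévy measure. The latter has positive Lebesgue measure. So the support of $\pi$ generates a dense subgroup of $\mathbb Z\times\mathbb R$.

The homomorphisms are $\eta(k,x)=e^{\theta k+(\alpha-2)x}$, and the condition on $\eta$ reads $\theta=\lambda(\alpha)$. Hence there is a measure $\mu$ on $\{\lambda<\infty\}$ with
$$H_k(r)=\int r^\alpha e^{k\lambda(\alpha)}\mu(d\alpha)\qquad(k\in\mathbb Z,\ r>0).$$
Equality holds for every $r$ because the right side is convex in $\log r$ and finite almost everywhere, hence continuous.

Since $H_0(0+)=0$, the measure $\mu$ gives no mass to $(-\infty,0]$. For $r\ge1$ we have $H_0^n(r)\le2r^2U_0^n(1)$, so $H_0(r)=O(r^2)$. Thus $\mu$ gives no mass to $(2,\infty)$. Finally, $H_k(1)<\infty$ for every $k$. Therefore $\mu\in\mathcal M$ and $H_k=H_k^\mu$.

**Step 6: identification.** By (14), (19) and (20),
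$$|\varphi_k-e^{iu_k\cdot\xi}\varphi_k^\mu|\le(1+16c^{-2})(H_k^\mu)^2.$$
For each $k$, the function $e^{iu_k\cdot\xi}\varphi^\mu$ is an eternal solution. Lemma 11 gives
$$\varphi_t(\xi)=\lim_{k\to-\infty}e^{iu_k\cdot\xi}\varphi_t^\mu(\xi)\qquad\text{for all }t,\xi.$$
Since $\varphi_0^\mu>0$, the functions $e^{iu_k\cdot\xi}$ converge pointwise to the continuous function $\varphi_0/\varphi^\mu_0$. By Lévy's continuity theorem, $u_k$ converges to some $u\in\mathbb R^d$. Hence $\varphi_t=e^{iu\cdot\xi}\varphi_t^\mu$ for all $t$. ∎

## 7. Proofs of the corollaries

**Corollary 2.** After a translation, the solution is $\varphi^\mu$. Let $t$ be the time at which the moments are finite. Suppose $\mu((0,2))>0$, and choose $p<q<2$ with $\mu((0,p])>0$. By (2), there is $c'>0$ such that
$$1-\varphi^\mu_t(r)\ge\frac{H^\mu_t(r)}{1+H^\mu_t(r)}\ge c'r^p\qquad(r\le1).$$
But $1-\varphi_t^\mu(r)\le2r^q\int|v|^qf_t(dv)$. This is a contradiction as $r\to0$.

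So $\mu=a\delta_2$ for some $a\ge0$. The stationary solution $e^{-a|\xi|^2}$ satisfies (2), and therefore equals $\varphi^\mu$. ∎

For cutoff kernels and for true Maxwell molecules, no single moment of order $q<2$ suffices. Take $\alpha\in(q,2)$ with $\lambda(\alpha)<\infty$, and $\mu=\delta_\alpha$. Then (2) and (5) give $f_t(|v|\ge R)=O(R^{-\alpha})$, so this non-Maxwellian eternal solution has a finite moment of order $q$.

**Corollary 3.** Section 5 showed that $\varphi^\mu_t$ is completely monotone in $|\xi|^2$. Bernstein's theorem gives the mixture representation.

Write $\mu=a\delta_2+\mu'$ with $\mu'(\{2\})=0$. The function $e^{-a|\xi|^2}\varphi^{\mu'}$ is an eternal solution satisfying (2) for $\mu$, so it equals $\varphi^\mu$. As $t\to-\infty$ we have $H_t^{\mu'}\to0$, and hence $\varphi_t^\mu\to e^{-a|\xi|^2}$.

If $\mu'\ne0$, then $H_t^{\mu'}(r)\to\infty$ as $t\to+\infty$ for every $r>0$. By (2), $\varphi^\mu_t(\xi)\to0$ for $\xi\ne0$. This implies vague convergence to zero. ∎

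**Corollary 4.** Suppose the claim fails. Then there are solutions $f^n$ with energy at most $E$, and times $t_n\to\infty$, such that $f^n_{t_n}$ stays a fixed distance away from all Maxwellians. Apply Lemma 12 to $t\mapsto f^n_{t_n+t}$, with $F_T(r)=Er^2$. A subsequence converges to an eternal solution with energy at most $E$. By Corollary 2 this limit is a Maxwellian, a contradiction. ∎
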